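\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\pal}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\epf}{\hfill$\square$\par\medskip}

\begin{document}

\title[Non-universality in the focusing NLS]{On non-universality of critical behaviour in the focusing nonlinear Schr\"odinger equation}
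\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare solutions to the focusing nonlinear Schr\"odinger equation with small dispersion and to its elliptic dispersionless limit near the first point of gradient catastrophe. According to the Universality Conjecture of Dubrovin, Grava and Klein, for generic analytic Cauchy data the difference is small and is described by the {\it tritronqu\'ee} solution to the Painlev\'e-I equation. We prove that the conjecture is false. For a nonempty open set of analytic data, periodic or rapidly decreasing and independent of the small parameter, the catastrophe is a generic elliptic umbilic, while on a fixed neighbourhood of it the perturbed solution is a smoothly modulated plane wave whose amplitude is as large as we please. In particular, the dispersionless system can cease to describe the semiclassical limit while its solution is still analytic.
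\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{du} B.~Dubrovin proposed a description of solutions to weakly dispersive Hamiltonian systems near a point of gradient catastrophe of the dispersionless limit. It consists of two Universality Conjectures, one for critical points in the domain of hyperbolicity (Type I) and one for the domain of ellipticity (Type II). We are concerned with the second. Its basic example, for which it was first stated in \cite{dgk}, is the Cauchy problem for the focusing nonlinear Schr\"odinger (NLS) equation
\beq\label{nls}
i\e\,\psi_t+\frac{\e^2}2\psi_{xx}+|\psi|^2\psi=0,\qquad \psi|_{t=0}=\sqrt{u_0}\,e^{iS_0/\e},\quad S_0'=v_0,
\eeq
with analytic data $u_0>0$, $v_0$ independent of $\e$. In the variables $u=|\psi|^2$, $v=\e\Im(\psi_x/\psi)$ this is a Hamiltonian perturbation of the elliptic system
\beq\label{dnls}
u_t+(uv)_x=0,\qquad v_t+vv_x-u_x=0 .
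\eeq

Suppose that the solution to \eqref{dnls} with the data $u_0,v_0$ first becomes singular at a point $(x_c,t_c)$ of elliptic umbilic catastrophe, where it takes the values $u_c,v_c$. The conjecture asserts that, for generic data, a complex combination $w$ of the variables $u,v$ of the perturbed solution satisfies
\beq\label{conj}
w=w_c+{\rm const}\cdot\e^{2/5}\,W_0\big(\e^{-4/5}z\big)+\OO\big(\e^{4/5}\big).
\eeq
Here $z$ is a complex linear combination of $x-x_c$ and $t-t_c$, and $W_0$ is the {\it tritronqu\'ee} solution to $W''=6W^2-Z$. In particular
\beq\label{weak}
|\psi(x_c,t_c)|^2\to u_c\quad\mbox{as}\quad\e\to0 .
\eeq
The statement reappears as the elliptic half of Part 3 of the Main Conjecture of \cite{dgkm}, where it is expected to hold for rapidly decreasing, periodic and other boundary conditions. Part 2 of that Main Conjecture says that the perturbed solution converges to the unperturbed one on compact subsets of $t<t_c$.

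For small times the convergence was proved by P.~G\'erard \cite{ge}. For special solutions defined by their scattering data the limit was followed up to and beyond the catastrophe in \cite{kmm,tvz}. M.~Bertola and A.~Tovbis \cite{bt} established the {\it tritronqu\'ee} asymptotics for a class of solutions defined by their reflection coefficients, for which the steepest descent method is known to apply at all $t\le t_c$. The absence of poles of $W_0$ in the sector $|\arg Z|<4\pi/5$ was proved in \cite{cht}. The direct scattering problem for data independent of $\e$ has been studied in \cite{fk,fhk}, and the influence of complex singularities of the data was explored numerically in \cite{cm}. These results leave the conjecture for general analytic data open.

We show that it is false, even in the weak form \eqref{weak}. The state of the perturbed solution at the critical point can be prescribed almost at will.

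\begin{theorem}\label{main}
Let $u_*>1$, $v_*\in\RR$ and $\delta>0$. There exist $d,\eta>0$ and real analytic functions $u_\circ>0$, $v_\circ$, holomorphic and bounded in a strip wider than $|\Im x|<d$, such that for all real analytic Cauchy data satisfying
\beq\label{ball}
|u_0/u_\circ-1|+|v_0-v_\circ|<\eta\quad\mbox{for}\quad|\Im x|<d
\eeq
the following holds.

{\rm (i)} The solution to \eqref{dnls} is real analytic on $\RR\times[0,t_c]$ except at one point $(x_c,t_c)$. This is a generic point of elliptic umbilic catastrophe, at which $u(\cdot,t_c)$ has a local maximum, and $|u_c-1|+|v_c|<\delta$.

{\rm (ii)} On a neighbourhood of $(x_c,t_c)$ independent of $\e$ the solution to \eqref{nls} satisfies, uniformly,
\beq\label{asy}
\psi=\big(\sqrt{\tilde u(x,t)}+\OO(\e)\big)\,e^{i\tilde S(x,t)/\e}.
\eeq
Here $\tilde u$, $\tilde v=\tilde S_x$ is a real analytic solution to \eqref{dnls} on this neighbourhood, and $|\tilde u-u_*|+|\tilde v-v_*|<\delta$.

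One can take $u_\circ$ exponentially decreasing and $v_\circ$ tending to constants at $\pm\infty$. One can also take $u_\circ,v_\circ$ periodic. In that case $u_0,v_0$ are assumed to have the same period, and $x_c$ is understood modulo the period.
\end{theorem}

For $2\delta<u_*-1$ this contradicts \eqref{conj} and \eqref{weak}. Since the neighbourhood contains points with $t<t_c$, it also contradicts Part 2 of the Main Conjecture of \cite{dgkm}. The failure occurs on an open set of data, which in the periodic case contains trigonometric polynomials. So it cannot be removed by a genericity assumption, or by requiring the data to be entire.

Let us explain the mechanism. The hodograph method gives $(x,t)$ as a function of the complex Riemann invariant $\al$, and the inverse function is multivalued. The dispersionless Cauchy problem selects a branch by continuation in time. The NLS equation selects a branch through the inequalities of the steepest descent method. In the class treated in \cite{bt} the two rules agree. We make them disagree by inserting into the hodograph map a factor $(\al-i)^{-i\kappa}$ with small $\kappa$. As $\al\to i$ this factor slowly turns the direction of time in the $\al$-plane, while the steepest descent contour turns through only two thirds of the same angle. After one and a half turns the contour can end on a second sheet. A conformal change of the spectral parameter then carries its endpoint to the prescribed position.

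Several of our tools are borrowed. Complex characteristics are classical \cite{ga}. The sign conditions on the phase are those of the $g$-function method \cite{dvz,kmm,tvz}, and the relation between the phase and the hodograph map is a form of the Abel transform of \cite{tv}. For the complex WKB method in this setting see \cite{fk,fhk}. Riemann--Hilbert problems built from eigenfunctions normalized at finite points were used in \cite{bm}.

Section \ref{s2} collects what we need about the dispersionless system. In Section \ref{s3} we construct the hodograph map just described. In Section \ref{s4} we turn it into an open set of Cauchy data and prove (i). Section \ref{s5} contains the proof of (ii). We write $\langle\la\rangle=1+|\la|$, and $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices.

\section{Dispersionless NLS: solutions, singularities and the phase}\label{s2}

\subsection{Complex characteristics and the hodograph map}

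Put
$$
p=-v/2,\quad q=\sqrt u,\qquad \al=p+iq,\quad\beta=p-iq .
$$
Then \eqref{dnls} reads $\al_t=(\al+p)\al_x$. From now on we shift the time so that the data are given at $t=-T$, where $T>0$ will be chosen later, and we write $x=2Ty$ on the initial line. The data are holomorphic functions $p_0(y)$, $q_0(y)$, and $\al_0=p_0+iq_0$, $\beta_0=p_0-iq_0$.

Let $\al=\al_0(y_1)$, $\beta=\beta_0(y_2)$, $p=(\al+\beta)/2$, and define $x,t$ as functions of $y_1,y_2$ by
\beq\label{char}
\pal_1x+(\beta+p)\,\pal_1t=0,\qquad\pal_2x+(\al+p)\,\pal_2t=0,
\eeq
with $(x,t)=(2Ty,-T)$ on the diagonal $y_1=y_2=y$. Eliminating $x$ gives
\beq\label{epd}
(\al-\beta)\,\pal_1\pal_2t=\tfrac32\big(\beta_0'(y_2)\,\pal_1t-\al_0'(y_1)\,\pal_2t\big),
\eeq
with $\pal_1t=-\pal_2t=T/(iq_0)$ on the diagonal.

\begin{lemma}\label{l-char}
Let $\Im y\ge0$ and let the data be holomorphic near the segment $[\bar y,y]$. Assume that $\al_0(y_1)\ne\beta_0(y_2)$ for all points $y_1,y_2$ of this segment with $\Im y_1\ge\Im y_2$. Then \eqref{char} has a unique holomorphic solution near the triangle formed by these pairs, and it depends continuously on the data.
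\end{lemma}

\pf Integrate \eqref{epd} from the diagonal along straight segments, in $y_2$ to get $\pal_1t$ and in $y_1$ to get $\pal_2t$. This is a linear Volterra system with bounded holomorphic coefficients, so its iterations converge uniformly. \epf

On the real slice $y_1=y$, $y_2=\bar y$ the functions $x,t$ are real and
\beq\label{hody}
dx+(\al+p)\,dt=2iq\,t_y\,dy ,
\eeq
where $t_y=\pal_1t$ is the Wirtinger derivative. So $y\mapsto(x,t)$ is a local diffeomorphism exactly where $dt\ne0$, and there $\al=\al_0(y(x,t))$ solves \eqref{dnls}. Where $\al_0$ is univalent we use $\al$ as the coordinate:
\beq\label{hod}
dx+(\al+p)\,dt=2iq\,t_\al\,d\al .
\eeq
Any real analytic solution $\al\mapsto(x,t)$ to this linear equation, on a simply connected domain in $q>0$, will be called a {\it hodograph map}.

\subsection{Critical points of Type II}

At a critical point $\al_c$ of $t$ we have $t_{\al\bar\al}=0$ by \eqref{epd}, and \eqref{hod} gives
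$$
x-x_c+(\al_c+p_c)(t-t_c)=iq_c\,t_{\al\al}(\al_c)\,(\al-\al_c)^2+\OO(|\al-\al_c|^3).
$$
Thus nondegenerate critical points of $t$ are the generic elliptic umbilic points of \cite[Section 3.2]{du}. The slightly stronger genericity condition of \cite{dgk} amounts to $t_{qq}(\al_c)\neq0$. It will also hold in our examples.

By a {\it domain} we mean below a closed region of bounded height lying between the real axis and a simple curve $\ell$ that runs from $p=-\infty$ to $p=+\infty$.

\begin{defi}
A domain is {\rm regular}, and is denoted $\Om(\tau)$, if $t=\tau$ on $\ell$, $t<\tau$ inside, and $|\nabla t|$ is bounded below on it by a positive constant.

A domain $\Om$ is {\rm critical} if $\ell$ contains a nondegenerate critical point $\al_c$ of $t$ which is a nondegenerate minimum of $t|_\ell$, and if, outside every neighbourhood of $\al_c$, both $|\nabla t|$ on $\Om$ and $t-t_c$ on $\ell$ are bounded below by positive constants.
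\end{defi}

Both properties survive a $C^3$-small change of $t$, after a small displacement of $\ell$.

\subsection{The phase and admissible points}

Let $R(\la;\al)=\sqrt{(\la-\al)(\la-\beta)}$. For fixed $\la$ the form
$$
\omega=R\,[dx+(\la+p)\,dt]=R\,[(\la-\beta)\,\pal_1t\,dy_1+(\la-\al)\,\pal_2t\,dy_2]
$$
is closed by \eqref{epd}. On the real slice
\beq\label{omega}
\omega=R\,[2iq\,t_\al\,d\al+(\la-\al)\,dt].
\eeq

A {\it contour with vertex $\al_1$} is a union $K=\gamma_0\cup\gamma_+\cup\gamma_-$ of three simple piecewise smooth arcs that start at $\al_1$ and are otherwise disjoint. The arc $\gamma_0$ ends with the segment $[i/2,0]$, and the rest of $K$ lies in $q>1/2$. The arcs $\gamma_\pm$ end with horizontal rays going to $\pm\infty$ at heights less than $1$. We cut $R(\la;\al_1)$ along $\gamma_0\cup\bar\gamma_0$ and take $R\sim\la$ at infinity. On the cut we use the boundary value from the side facing $\gamma_+$. The {\it phase} at $\al_1$ is
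\beq\label{phase}
h(\la)=\int_{\al=\la}^{\al=\al_1}\omega ,
\eeq
where $R(\la;\al)$ is continued along the path from its value at $\al=\al_1$. The path is immaterial, since a double cover of a disc with one branch point is simply connected. As $R$ vanishes at the lower limit, $h/R(\la;\al_1)$ is holomorphic in $\la$. By \eqref{omega},
\beq\label{hloc}
h=-\tfrac43\,iq_1\,t_\al(\al_1)\,R(\la;\al_1)\,(\la-\al_1)+\OO(|\la-\al_1|^{5/2}).
\eeq

\begin{defi}\label{d-adm}
The point $\al_1$ is {\rm admissible} if, for some contour $K$ and some $c>0$,
$$
0\le\Im h<2\ \mbox{ on }\gamma_0,\qquad \Im h\le0\ \mbox{ on }\gamma_+,\qquad\Im h\ge0\ \mbox{ on }\gamma_-,
$$
and $|\Im h|\ge c\min(|\la-\al_1|^{3/2},|\la-\al_1|)$ on $K$.
\end{defi}

By \eqref{hloc}, $dt\ne0$ at an admissible point.

\subsection{Main examples of hodograph maps}

\begin{exam}\rm
The {\it lens} solution $u=-1/t$, $v=x/t$ has the hodograph map $(x,t)=(2p/q^2,-1/q^2)$ and the phase
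$$
h^\circ(\la;\al)=-\frac2{q^2}\int_\al^\la R(s;\al)\,ds .
$$
On the real axis $\Im h^\circ=\pi/2$ to the right of $\gamma_0$ and $\Im h^\circ=-\pi/2$ to the left.
\end{exam}

\begin{exam}\rm
A {\it source} at the point $s$ is the complex solution $(x,t)=(s-3p,1)\,R(s;\al)^{-3}$ to \eqref{char}. Its phase is $R(\la;\al)^3R(s;\al)^{-3}/(\la-s)$.
\end{exam}

In both cases the stated phase vanishes at $\al=\la$ and satisfies $\pal_\al h=R\,(\la-\beta)t_\al$, $\pal_\beta h=R\,(\la-\al)t_\beta$, which is \eqref{phase}.

A {\it model} is a hodograph map of the form
\beq\label{model}
(x,t)=\Big(\frac{2p}{q^2},-\frac1{q^2}\Big)+2\Re\int\frac{(s-3p,\,1)}{R(s;\al)^3}\,d\nu(s).
\eeq
Here $\nu$ is a compactly supported complex measure on a {\it cut}, that is, on a closed connected subset of $q>1/2$ containing a vertical ray. The model is defined on the component of the complement of the cut adjacent to the real axis, with $R(s;\al)=s-p$ at $q=0$. Its phase at $\al$ is
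\beq\label{hmodel}
h=h^\circ(\la;\al)+R(\la;\al)^3\big[C(\la)+\overline{C(\bar\la)}\big],\qquad C(\la)=\int\frac{d\nu(s)}{R(s;\al)^3(\la-s)} .
\eeq
In particular
\beq\label{hinf}
h=t(\al)\,\la^2+x(\al)\,\la+\OO(\log|\la|),\qquad\la\to\infty .
\eeq

We measure a change of a model on a set of bounded height by the supremum of $\langle\al\rangle^2$ times its derivatives of order at most three.

\begin{lemma}\label{l-stab}
Let $\al_1$ be admissible for a model, with contour $K$. There is a neighbourhood of $\al_1$ all of whose points are admissible for every model sufficiently close to the given one near $K$. The contour has to be changed only near its vertex.
\end{lemma}

\pf Near the vertex we translate the contour and use \eqref{hloc}. Elsewhere we integrate \eqref{omega} along $K$. On the path $R=\pm(\la-p)+\OO(1)$, so $R$ and $\Im[R\,(\la-\al)]$ are $\OO(\langle\la\rangle)$. Since $dt$ is real, a change $\Delta t$ of $t$ changes the phase by $\Delta h$ with
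\beq\label{dh}
|\Im\Delta h(\la)|\le{\rm const}\,\langle\la\rangle\int_K|\nabla\Delta t|\,|d\al| .
\eeq
For the same reason a small displacement of the vertex changes $\Im h$ by a small multiple of $\langle\la\rangle$. \epf

\section{Deformations of the lens solution}\label{s3}

The goal of this section is to place an admissible point over a point of catastrophe.

\begin{theorem}\label{t-model}
Let $\Im\al_*>1$. There is a model with the following properties.

{\rm 1)} It has a critical domain $\Om$ on which $t<-3/4$, with $\al_c$ arbitrarily close to $i$. Moreover $t_{qq}(\al_c)\ne0$, and the set $\Om\cap\{t\le t_c\}$ approaches $\al_c$ from below, within the angle $\pi/3$ from the vertical.

{\rm 2)} It has an admissible point $\tilde\al$, arbitrarily close to $\al_*$, with $(x,t)(\tilde\al)=(x,t)(\al_c)$.

{\rm 3)} For some $H\ge3$ the domain $\Om$ lies in $q<H-1$, the contour of $\tilde\al$ without its horizontal rays lies in $|\la|<H-1$, and $\nu$ is supported at finitely many points of the ray $[3iH,i\infty)$.
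\end{theorem}

\subsection{Deformation-I: the twist}\label{s31}

Start with a model and a point $\al_\dagger$ on the upper boundary of a regular domain. Choose the coordinate $w={\rm const}\cdot(\al-\al_\dagger)$ so that $t=t(\al_\dagger)-2\Re w+\OO(|w|^2)$. Fix a small $\xi_0>0$ and add sources at the points $w(s)=-\xi$, $0\le\xi\le\xi_0$, with
$$
d\nu=c\,\kappa\,\xi^{3/2-i\kappa}\,d\xi,\qquad\kappa>0 .
$$
Away from this segment the model changes by $\OO(\kappa)$. The change of $t$ is
$$
\Delta t=\Re\Big[c\,\kappa\int_0^{\xi_0}\frac{\xi^{3/2-i\kappa}}{(\xi+w)^{3/2}}\,k(\xi,\bar w)\,d\xi\Big],
$$
where $k$, a constant multiple of $(s-\bar\al)^{-3/2}$, is holomorphic and nonzero in the polydisc of radius $2\xi_0$. Expand $k$ in powers of $\xi$ and use
\begin{multline*}
\int_0^{\xi_0}\frac{\xi^{n+3/2-i\kappa}}{(\xi+w)^{3/2}}\,d\xi={\rm B}\big(n+\tfrac52-i\kappa,\,i\kappa-n-1\big)\,w^{n+1-i\kappa}\\
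+\sum_{j\ge0}\binom{-3/2}{j}\frac{\xi_0^{\,n+1-j-i\kappa}\,w^j}{n+1-j-i\kappa},
\end{multline*}
where ${\rm B}$ is the beta function. The factor $\kappa$ cancels the simple poles at $\kappa=0$, and the resulting series converge for small $w$. Therefore
$$
\Delta t=\Re\big[w^{1-i\kappa}A_1+A_2\big]
$$
with $A_1,A_2$ holomorphic in $(w,\bar w,\kappa)$ near the origin. The square bracket vanishes at $\kappa=0$, so $A_2=-wA_1$ there. The term $n=0$, $j=1$ shows that $A_1(0,0,0)=\frac{3i}2c\,k(0,0)$. We choose $c$ so that this number equals $-2$.

We continue these formulae to the sheets $|\arg w|\le10\pi$ of the logarithmic covering. There
\beq\label{tw}
|\nabla\Delta t|=\OO\Big(\kappa\log\frac1{|w|}\Big),\qquad -t_w=a\,w^{-i\kappa}+b+\OO(|w|),
\eeq
with constants $a=1+\OO(\kappa)$, $b=\OO(\kappa)$. Let $(x_\dagger,t_\dagger)$ be the limit of the new map at $w=0$ and put
$$
Z=\frac i{2q_\dagger}\big[x-x_\dagger+(\al_\dagger+p_\dagger)(t-t_\dagger)\big],\qquad\Re Z=\frac{t_\dagger-t}2 .
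$$
By \eqref{hod}, $dZ=-t_w\,dw+\OO(|w|)|dw|$. Hence
\beq\label{Z}
Z=\frac a{1-i\kappa}\,w^{1-i\kappa}+b\,w+\OO(|w|^2),
\eeq
and
\beq\label{logZ}
\log Z=(1-i\kappa)\log w+\OO(\kappa+|w|),
\eeq
together with the first derivatives in $\log w$.

We fix a small $\rho_0\ll\xi_0$, work in the disc $|w|\le2\rho_0$, and let $\kappa\to0$. Put
$$
r=e^{-3\pi/\kappa},\qquad w_1=r\,e^{9\pi i/16}.
$$
For $|w|\asymp r$ we have $w^{-i\kappa}\to-1$. So on all the sheets
\beq\label{rev}
Z=-w+o(r),\qquad dZ=-dw+o(1)|dw|\qquad\mbox{for}\quad|w|\asymp r .
\eeq
Thus {\it at the scale $r$ the twist reverses the direction of $\nabla t$}.

Call the set $|\arg Z|<3\pi/4$, $r^2\le|w|\le2\rho_0$ the {\it physical sheet}. By \eqref{logZ} it projects injectively to the $w$-plane, $Z$ is a coordinate on it, and for $|w|\asymp\rho_0$ it carries the principal value of $\arg w$. Let $\tau_1>\tau_2$ be the values of $t$ on this sheet at the points $w_1(1+\kappa)$ and $w_1(1+2\kappa)$. The sets $t\le\tau_j$ are given on it by inequalities $\Re Z\ge r\sin\frac\pi{16}+o(r)$. Outside the disc we have made only an $\OO(\kappa)$ change of the model near the original regular domain, and of the level. Hence these sets extend to regular domains $\Om(\tau_1)\supset\Om(\tau_2)$.

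It remains to move the sources out of $\Om(\tau_2)$. Let $\Gamma$ be the following simple arc. It leaves $w=0$ along the negative axis until it meets the curve $t=\tau_1$ of the physical sheet. It follows this curve through $w_1(1+\kappa)$ out to $|w|=\rho_0/2$, where $\arg w$ is close to $-\pi/2$. It then goes clockwise along this circle to the negative axis, and along the axis to $w=-\xi_0$. The arc does not enter the interior of $\Om(\tau_1)$. For $\al$ near the real axis, Cauchy's theorem allows us to replace the segment of sources by $\Gamma$. We obtain a model with the regular domain $\Om(\tau_2)$, provided that $\Gamma$ can be joined to the old cut outside this domain. This will be so in both applications.

\subsection{Deformation-II: an admissible point on the second sheet}

Apply the twist to the lens solution at $\al_\dagger=i$. Then $w=i(\al-i)$, and the cut is $\Gamma$ continued vertically upwards. Let $\al_1$ be the point $w=w_1$. It lies outside $\Om(\tau_1)$.

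\begin{lemma}\label{l-twin}
For small $\rho_0$ and sufficiently small $\kappa$ the point $\al_1$ is admissible. There is an interior point $\al_2$ of $\Om(\tau_2)$ with
$$
(x,t)(\al_2)=(x,t)(\al_1),\qquad w(\al_2)=w_1\big(1+2\pi\kappa+o(\kappa)\big).
$$
\end{lemma}

\pf Put $\hat\rho=\max(\rho,r)$. We begin the arcs $\gamma_j$, $j=0,\pm1$, with the spirals
$$
w=w_1+\rho\,e^{i\vartheta_j},\qquad\vartheta_j=\frac{2\kappa}3\log\hat\rho+\frac{3\pi j}8,\qquad0\le\rho\le\rho_0 .
$$
From their ends we continue $\gamma_\pm$ horizontally in the $\al$-plane, and $\gamma_0$ straight to $i/2$ and then to $0$.

{\it The contour avoids $\Gamma$.} Fix a large $M$. For $|w|\le Mr$ the spirals lie in the angle $|\arg(w-w_1)|\le3\pi/8+o(1)$. By \eqref{rev}, $\Gamma$ consists there of a segment of the negative axis and of a curve through $w_1(1+\kappa)$ whose tangent is nearly parallel to the imaginary $w$-axis. On both pieces $|\arg(w-w_1)|\ge7\pi/16-o(1)$. For $Mr\le|w|\le\rho_0/2$ we have, up to errors $\OO(M^{-1}+\rho_0+\kappa)$, $\arg w=\vartheta_j$ on the spirals and $\arg w=\kappa\log|w|-\pi/2$ on the level curve that forms part of $\Gamma$. The difference
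$$
-\frac\kappa3\log|w|+\frac{3\pi j}8+\frac\pi2
$$
lies in $[\pi/8,15\pi/8]$. The remaining parts of $K$ and $\Gamma$ are clearly disjoint.

{\it The point $\al_2$.} Following $K$ inwards we reach $w_1$ with $\arg w_1=9\pi/16-2\pi$. On the physical sheet $\arg Z=\arg w+3\pi+o(1)$ at $|w|=r$, so there $\arg w_1=9\pi/16-4\pi$. Since $w^{-i\kappa}=|w|^{-i\kappa}e^{\kappa\arg w}$, formula \eqref{Z} shows that
$$
Z(\al_1)-Z_{\rm phys}(w_1)=-2\pi\kappa\,w_1\,(1+o(1)).
$$
Now \eqref{rev} gives the required point $\al_2$. It is interior to $\Om(\tau_2)$ because $2\pi>2$.

{\it The phase on the spirals.} Let $\la$ and $\al$ lie on the same spiral, with parameters $\rho$ and $\theta\rho$, $0<\theta<1$. Between them $\vartheta_j$ changes by at most $\kappa|\log\theta|$, and $|w|\asymp\hat\rho$ on the spirals. Using \eqref{tw} we get
$$
\frac{\la-\al}{\la-\al_1}=(1-\theta)(1+\OO(\kappa)),
$$
$$
2iq\,t_\al\,d\al=2\hat\rho^{-i\kappa}(\la-\al_1)\big(1+\OO(\rho_0+\kappa+\kappa|\log\theta|)\big)\,d\theta .
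$$
The second term of \eqref{omega} is smaller by a factor $\OO(\rho_0)$. Therefore
$$
h=-\tfrac43\,\hat\rho^{-i\kappa}R(\la;\al_1)\,(\la-\al_1)\,\big(1+\OO(\rho_0+\kappa)\big).
$$
Here $\la-\al_1=-i\rho\,e^{i\vartheta_j}$ and $R=\pm\sqrt{2\rho}\,e^{i\vartheta_j/2}(1+\OO(\rho_0))$. The sign is plus for $j=0,1$ and minus for $j=-1$, as one sees at $\rho=\rho_0$. The factor $\hat\rho^{-i\kappa}$ cancels:
\beq\label{hspiral}
h=\pm\frac{4\sqrt2}3\,i\,\rho^{3/2}e^{9\pi ij/16}\big(1+\OO(\rho_0+\kappa)\big).
\eeq
As $\cos(9\pi/16)<0$, the inequalities of Definition \ref{d-adm} hold on the spirals.

{\it The phase on the rest of $K$.} By \eqref{dh} and \eqref{tw}, $\Im h$ differs there by $o(1)\langle\la\rangle$ from the imaginary part of $h^\circ(\la;i)=-2\int_i^\la\sqrt{s^2+1}\,ds$. On $[0,i)$ the latter belongs to $(0,\pi/2]$. It has the required signs at the initial points of the horizontal rays, by \eqref{hspiral}. Along these rays $\Im\sqrt{s^2+1}$ is bounded below by a positive constant, so $\mp\Im h^\circ$ grows linearly along $\gamma_\pm$. \epf

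The segment from $\al_2$ to the point $w_1(1+\kappa)$ of $\Gamma$ avoids $K$, and $t$ increases along it. We call it the {\it access segment}.

\subsection{Deformation-III: moving the admissible point}

We take $\rho_0\ll\Im\al_*-1$, so that $\al_*$ lies above $K\cup\Om(\tau_2)$.

\begin{lemma}\label{l-finger}
There are models, converging to the model of Lemma \ref{l-twin} near $\Om(\tau_2)$, for which $\al_*$ is admissible and $(x,t)(\al_*)$ converges to the old value of $(x,t)(\al_1)$. The access segment reaches their cuts before meeting their contours.
\end{lemma}

\pf Choose a smooth Jordan domain $D$ in $q>3/4$ that contains $\Gamma$ and $\al_*$, such that its closure meets $K\cup\Om(\tau_2)$ only at $\al_1$ and its boundary is straight near $\al_1$. A thin neighbourhood of $\Gamma$, with one branch along $[w_1,w_1(1+\kappa)]$ and another leading to $\al_*$, will do. Let $D_n$ be obtained by removing from $D$ a channel of width $1/n$ along a fixed smooth arc from $\al_1$ to $\al_*$. The channel ends with a straight segment through $\al_*$.

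Map the exterior of $D_n$ conformally onto that of $D$ by $\phi_n$, with $\phi_n(\infty)=\infty$ and $\phi_n'(\infty)>0$. We use standard facts on conformal maps, see \cite{po}. By the Carath\'eodory kernel theorem $\phi_n$ tends to the identity. By Beurling's estimate, $\phi_n$ takes connected sets of small diameter to sets of small diameter, uniformly in $n$. So the convergence is uniform up to $\pal D$, and the image of the channel, which is cut off by a short crosscut, shrinks to $\al_1$. Composing with automorphisms of the exterior of $D$ that fix $\infty$ and tend to the identity, we arrange that $\phi_n(\al_*)=\al_1$.

Next let $\chi_n$ map the upper half-plane $\CC^+$ onto the upper side of the curve $\phi_n^{-1}(\RR)$, fixing $\al_*$ and $\infty$. By Rad\'o's theorem $\chi_n$ tends to the identity. Put $f_n=\phi_n\circ\chi_n$ and $D_n'=\chi_n^{-1}(D_n)$. Then $f_n$ maps the part of $\CC^+$ outside $D'_n$ onto the part outside $D$, preserves $\RR$ and $\infty$, and takes $\al_*$ to $\al_1$. By reflection it is conformal at $\al_*$ and along $\RR\cup\{\infty\}$.

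Let $h$ be the phase at $\al_1$. By \eqref{hmodel} it is holomorphic in $\CC^+\setminus(\gamma_0\cup\Gamma)$. Put $h_n=h\circ f_n$ and $K_n=f_n^{-1}(K)$, and consider
$$
\frac{h_n(\la)-h^\circ(\la;\al_*)}{R(\la;\al_*)^3}.
$$
Both terms of the numerator change sign across $f_n^{-1}(\gamma_0)$, vanish to order $3/2$ at $\al_*$, and have the same imaginary part $\pm\pi/2$ on $\RR$. So the quotient is holomorphic outside $D_n'$ and at $\al_*$, real on $\RR$, and $\OO(1/\la)$ at infinity. Reflect it in the real axis and apply Cauchy's formula. The term $h^\circ/R^3$ is holomorphic inside $D_n'$ and drops out of the integral. We obtain \eqref{hmodel} for $h_n$, with
$$
d\nu_n=\frac{h_n(s)\,ds}{2\pi i}
$$
on the curve $\pal D_n'$, indented into $D'_n$ at $\al_*$. Thus $h_n$ is the phase at $\al_*$ of the model with the measure $\nu_n$. Its cut is the region bounded by this curve, continued upwards by a ray.

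The inequalities of Definition \ref{d-adm} pass from $h$ on $K$ to $h_n$ on $K_n$. Near $\RR\cup\{\infty\}$ the map $f_n$ is close to the identity and $h_n'=\OO(\langle\la\rangle)$. So the three ends of $K_n$ can be straightened to the required form, and $\al_*$ is admissible. The convergence of $(x,t)(\al_*)$ follows from \eqref{hinf}.

Finally let $k$ be holomorphic near the closure of $D$. The walls of the channel have bounded length, and $h_n\to h(\al_1)=0$ on them. Hence
$$
\int k\,d\nu_n\to\frac1{2\pi i}\oint_{\pal D}k\,h\,ds=\int k\,d\nu ,
$$
where the equality follows from \eqref{hmodel}. The convergence is uniform on bounded families of $k$, which proves the convergence of the models near $\Om(\tau_2)$. The last claim holds because $K_n$ is close to the union of $K$ and the channel. \epf

\subsection{Deformation-IV: creating the catastrophe}

We now prove Theorem \ref{t-model}. Fix a model of Lemma \ref{l-finger} with $n$ large, and move $\al_2$ slightly so that $(x,t)(\al_2)=(x,t)(\al_*)$. By Lemma \ref{l-stab} there is a neighbourhood $\mathcal W$ of this point of the $(x,t)$-plane that is covered by admissible points close to $\al_*$, even after a small change of the model near the contour $K$ of $\al_*$. All the remaining changes will be arbitrarily small near $K$. So it suffices to create the catastrophe inside $\mathcal W$.

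By \eqref{rev}, $\nabla t(\al_2)$ points nearly downwards in the $\al$-plane. In order that $u$ have a maximum at the catastrophe, we reverse this direction by a second twist, at $\al_\dagger=\al_2$. We take its $\xi_0$ so small that the new sources avoid $K$. They are joined to the old cut by way of the access segment. If the new $\kappa$ is small enough, Section \ref{s31} gives a regular domain $\Om(\tau)$ and a point $\al_3$ of its upper boundary at which $(x,t)\in\mathcal W$ and $\nabla t$ points nearly upwards. The point $\al_3$ is joined to the cut by a segment that otherwise avoids $K\cup\Om(\tau)$.

Put $\al=\al_3+c_1\varsigma\,\zeta$ with a small $\varsigma>0$, where $c_1$ is chosen so that $t=\tau-\varsigma\Re\zeta+\OO(\varsigma^2|\zeta|^2)$. Add to $\nu$ the point mass $c_2\varsigma^{5/2}$ at $\al_3$. For a suitable constant $c_2$, \eqref{model} gives
$$
\frac{\tau-t}\varsigma\to\Re\Big(\zeta+\frac23\,\zeta^{-3/2}\Big),\qquad\varsigma\to0,
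$$
with all derivatives, on compact subsets of $\Re\zeta>0$. In $\Re\zeta\ge1$ the limit has the single critical point $\zeta=1$. It is nondegenerate, and it is the strict and nondegenerate maximum, equal to $5/3$, of the limit on the line $\Re\zeta=1$. Take the domain $\Om(\tau-\varsigma)$ of the model before this change. For $|\zeta|\le M$ it converges to the half-plane $\Re\zeta\ge1$. On the rest of it $t$ has changed by $\OO(\varsigma M^{-3/2})$ and $\nabla t$ by $\OO(M^{-5/2})$. Hence, for large $M$ and small $\varsigma$, it becomes a critical domain $\Om$ after a small displacement of its boundary near $\zeta=1$. The set $t\le t_c$ in $\Om$ approaches $\al_c$ through an angle close to $|\arg(\zeta-1)|\le\pi/4$, whose bisector points nearly downwards. This proves 1) and 2).

To obtain 3) we use Runge's argument. Choose $H$ large enough for $\Om$ and $K$, and a small closed neighbourhood $\mathcal N$ of $\Om\cup K$ in $q\ge0$ that avoids the cut. The source at $s$ is a holomorphic function of $s$ on a connected neighbourhood of the cut, with values in the weighted $C^3$ space on $\mathcal N$. A linear functional that annihilates the sources on the ray $[3iH,i\infty)$ annihilates them all, by the identity theorem. By the Hahn--Banach theorem the integral in \eqref{model} is a limit on $\mathcal N$ of finite combinations of sources on this ray. A sufficiently good approximation retains 1) and 2). \epf

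\section{The Cauchy data}\label{s4}

Fix a model of Theorem \ref{t-model} with $\al_*=-v_*/2+i\sqrt{u_*}$. The remaining parameters are chosen in the following order: first a large $T$; then large numbers $Y$, $\Lambda$, $L_1$; then a large $L$ and a small $\eta$.

\subsection{Definition of the data}

By 3) the model has the form
$$
x=2p/q^2+X(p,q^2),\qquad t=-1/q^2+\Theta(p,q^2),
$$
where $X=\OO(\langle p\rangle^{-2})$ and $\Theta=\OO(\langle p\rangle^{-3})$ are holomorphic for $|\Im p|\le3H-1$, $|q|\le1/2$. The equations $t=-T$, $x=2Ty$ read
$$
q^{-2}=T+\Theta,\qquad y=p+\frac{X+2p\,\Theta}{2T}.
$$
For large $T$ the contraction principle solves them in the strip $|\Im y|\le2H+1$:
\beq\label{mdata}
p=y+P_1(y),\quad q=T^{-1/2}(1+Q_1(y)),\qquad|P_1|+|Q_1|\le\frac{C}{T\langle y\rangle^2}.
\eeq
These are the {\it model data}. We modify them far from the origin. In the decreasing case we put $P=L\tanh(y/L)$ and
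$$
p_\circ=P+P_1,\qquad q_\circ=\frac{1+Q_1}{\sqrt T\cosh(y/L)} .
$$
In the periodic case we put $P=L\sin(y/L)$ and
$$
p_\circ=P+\sum_{n\in\mathbb Z}P_1(y-2\pi nL),\qquad q_\circ=\frac1{\sqrt T}\Big(1+\sum_{n\in\mathbb Z}Q_1(y-2\pi nL)\Big).
$$
The functions in Theorem \ref{main} are $u_\circ=q_\circ^2$, $v_\circ=-2p_\circ$, and $d=4TH$. All the data \eqref{ball} satisfy
\beq\label{glob}
|p_0-P|\le C/T,\qquad|q_0|^2\le2/T\qquad\mbox{for}\quad|\Im y|<2H,
\eeq
with $C$ independent of the parameters. On every bounded part of this strip they converge to the model data as $L\to\infty$, $\eta\to0$.

On such a bounded part $\al_0'$ and $\beta_0'$ are close to $1$. So $\al_0$ is univalent and Lemma \ref{l-char} applies for $0\le\Im y\le H$. For the model data it reproduces the model above the initial curve $\al_0(\RR)$: near this curve by uniqueness, and elsewhere by analytic continuation. Consequently {\it the hodograph map of the data converges to the model, with all derivatives, on bounded subsets of $0\le\Im y\le H$}.

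\subsection{The dispersionless solution}

\begin{lemma}
Statement {\rm (i)} of Theorem \ref{main} holds.
\end{lemma}

\pf Let $y'$ be a real point at distance at least $L_1$ from the origin, or from $2\pi L\mathbb Z$ in the periodic case. Put $y=y'+q_0(y')z$, subtract $p_0(y')$ from $p_0$, and divide both functions by $q_0(y')$. This does not change \eqref{epd} or its Cauchy data. On $|z|\le2\sqrt T$ the rescaled data are uniformly close to $p_0=kz$, $q_0=1$, where $k=P'(y')\in[-1,1]$, if $L_1,L$ are large and $\eta$ is small. For these linear data \eqref{epd} gives
$$
t+T=\int_0^{\Im z}\frac{2T\,ds}{(1+ks)^3}.
$$
The value $t=-2/3$ is reached at some $\Im z\le\sqrt{3T/2}$, and until then $1+k\Im z\ge2^{-1/2}$. By Lemma \ref{l-char}, the function $t$ of our data increases along the vertical line through $y'$, with positive derivative, from $-T$ to beyond $-3/4$. On this segment $x-2Ty'$ is bounded uniformly in $y'$.

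For $|\Re y|\le2L_1$ the hodograph map is close to the model. There we use the part of $\Om$ above the initial curve, with $\ell$ displaced so that it passes through the new critical point. By the previous paragraph $\ell$ can be continued over the remaining values of $\Re y$, periodically in the periodic case, as a graph on which $t_c+c\le t\le-3/4$ for some $c>0$.

Between the real $y$-axis and $\ell$ the function $t$ has no interior critical points, so $t>-T$ there. On the subset $t<t_c$, which does not meet $\ell$, the map $y\mapsto(x,t)$ is a local diffeomorphism into $\RR\times[-T,t_c)$. It is proper because $x-2T\Re y$ is bounded. So it is a covering, and it has one sheet because it is bijective on the initial line. Its inverse is the required solution. By \eqref{hody} it extends analytically through every point of the line $t=t_c$ except the image of the critical point. The other claims follow from property 1) of Theorem \ref{t-model}. \epf

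\subsection{The phase of the data}

Let $\al_1$ range over a small closed neighbourhood $\mathcal V$ of $\tilde\al$, with the contours $K$ of Lemma \ref{l-stab}. For all the data \eqref{ball} the hodograph map takes $\mathcal V$ diffeomorphically onto a neighbourhood of $(x_c,t_c)$. The inverse map
$$
\al_1(x,t)=-\tilde v/2+i\sqrt{\tilde u}
$$
is the solution in statement (ii). From now on $(x,t)$ denotes the image of $\al_1$. We may assume that $t\le-3/4$.

On the complexified initial line we take the principal branches
\beq\label{Rphi}
R=(\la-p_0)\sqrt{1+\frac{q_0^2}{(\la-p_0)^2}},\qquad\varphi=\arctan\frac{q_0}{\la-p_0},
\eeq
and $dx=2T\,dy$. Suppose that $|\Re\la|\le\Lambda$ and $0\le\Im\la\le H-1$, and restrict $y$ to the rectangle $|\Re y|\le\Lambda+Y$, $|\Im y|\le H$. There the functions \eqref{Rphi} have one short cut. It joins the turning points $y_\al$, $y_\beta$, where $\al_0(y_\al)=\beta_0(y_\beta)=\la$. These points equal $\la\mp iT^{-1/2}+\OO(1/T)$. Integrating along the left bank we find
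\beq\label{Pi}
\Pi(\la):=\int_{y_\al}^{y_\beta}R\,dx=i\pi+o(1),\qquad T\to\infty .
\eeq
Unless stated otherwise, paths of integration neither cross the cut nor pass above it.

Let $y^0$ be the real zero of $p_0$ near the origin, so that $\al^0=\al_0(y^0)$ lies on $\gamma_0$. Integrating along $\gamma_0$ in the $\al$-plane, put
\beq\label{G}
G(\la)=\int_{\al^0}^{\al_1}\omega,\qquad h(\la)=\int_{y_\al}^{y^0}R\,dx+G(\la).
\eeq
The function $G$ is holomorphic off $\gamma_0\cup\bar\gamma_0$.

\begin{lemma}\label{l-phase}
The function $h$ of \eqref{G} satisfies the inequalities of Definition \ref{d-adm} on the part $|\Re\la|\le\Lambda$ of $K$. It changes sign across $\gamma_0$, and $h/R(\la;\al_1)^3$ is holomorphic and nonzero at $\al_1$.
\end{lemma}

\pf Let $\la$ lie above the initial curve, and consider the triangle of Lemma \ref{l-char} for $y=y_\al$. Its upper half is bounded by the diagonal, the real slice and the characteristic $y_1=y_\al$. The form $\omega$ is closed, $R\ne0$ inside, and $\omega=0$ on the characteristic. By Stokes' theorem $\int_{y_\al}^{y^0}R\,dx=\int_\la^{\al^0}\omega$. So \eqref{G} agrees with \eqref{phase}, which gives the behaviour at $\al_1$ and the change of sign above $\al^0$. Below $\al^0$ both terms of \eqref{G} change sign.

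For the model data \eqref{G} is the phase of the model for all $\la$ under consideration, by analytic continuation. Both terms of \eqref{G} depend continuously on the data, and near the vertex we have \eqref{hloc}. Hence the inequalities persist. \epf

\section{Semiclassical asymptotics near the critical point}\label{s5}

For every $\e>0$ the problem \eqref{nls} has a global smooth solution, which is of Schwartz class or is periodic up to a constant phase factor. It is bounded with all derivatives on $\RR\times[-T,0]$. The equation is the compatibility condition of the Zakharov--Shabat system \cite{zs}
$$
\e\Psi_x=U\Psi,\qquad\e\Psi_t=\left[\la U+\frac i2\begin{pmatrix}|\psi|^2&\e\psi_x\\ \e\bar\psi_x&-|\psi|^2\end{pmatrix}\right]\Psi,\qquad U=\begin{pmatrix}-i\la&\psi\\-\bar\psi&i\la\end{pmatrix}.
$$
We specify its solutions on the complexified initial line and evaluate them at $(x,t)$. The Wronskian $[f,g]=\det(f,g)$ of two solutions is constant. Constants in the estimates $\OO(\e)$ may depend on the data, but are uniform in $\al_1\in\mathcal V$.

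By Lemma \ref{l-phase} the three arcs of $K$ reach $\al_1$ inside the three sectors where $\Im h\ne0$. We bend them within these sectors so that $\Re h=0$ on $K$ near $\al_1$. The set $K\cup\bar K$ divides the $\la$-plane into the right and left regions $D_+$, $D_-$ and the upper and lower regions $D_\uparrow$, $D_\downarrow$.

\subsection{WKB solutions}

At $t=-T$ the substitution
$$
\Psi=e^{iS_0\sigma_3/2\e}\,e^{-i\varphi\sigma_1/2}\,W
$$
gives
\beq\label{W}
dW=\Big(-\frac i\e R\,dx\,\sigma_3+\frac i2\,d\varphi\,\sigma_1\Big)W .
\eeq

\begin{lemma}\label{l-wkb}
Let $R,\varphi$ be continued along a path on which $\Im(R\,dy)\ge c\,|dy|$ and $|d\varphi|\le m\,|dy|$. If $\e m$ is small, the solution with $W=(1,0)^{\rm T}$ at the initial point is
$$
W=\binom1\mu\exp\Big(-\frac i\e\int R\,dx+\frac i2\int\mu\,d\varphi\Big),\qquad|\mu|\le\frac{\e m}{4Tc}.
$$
If $\Im(R\,dy)\le-c\,|dy|$, the same holds with the components interchanged and $R$ replaced by $-R$.
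\end{lemma}

\pf The ratio $\mu=W_2/W_1$ satisfies $d\mu=\frac{2i}\e\mu R\,dx+\frac i2(1-\mu^2)\,d\varphi$. So $d|\mu|\le(m-4Tc|\mu|/\e)\,|dy|$ as long as $|\mu|\le1$. \epf

We call these solutions of the {\it first} and the {\it second kind}. Let $Y\ge10H$. We define six solutions, by the straight paths indicated below.

\begin{center}
\begin{tabular}{c|c|c|c}
range of $\la$ & first kind & second kind & normalized at\\ \hline
$D_+$ & $f_1$, from $-Y-iH$ & $f_2$, from $-Y+iH$ & $y=-Y$\\
$D_-$ & $f_3$, from $Y+iH$ & $f_4$, from $Y-iH$ & $y=Y$\\
$D_\uparrow$ & $\phi$, from $-\infty$ & $\chi$, from $+\infty$ & $y=-Y$
\end{tabular}
\end{center}

The normalization is that the leading component of $W$ equals $1$. The lemma applies with $m=\OO(\langle\la\rangle^{-1})$. Indeed, $\pm\Re R\ge1$ on the segment $\Re y=\mp Y$ for $\la\in D_\pm$, and $\Im R\ge1/4$ on the real axis for $\Im\la\ge1/2$. The solutions $\phi$, $\chi$ are obtained by sending the initial point to infinity, and they decay there. All six are holomorphic in $\la$ up to the boundaries of the regions.

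Further paths are available when $\la\in K$ and $|\Re\la|\le\Lambda$. On the lines $\Im y=\pm H$, inside the rectangle used in \eqref{Pi}, we have $\mp\Im R\ge1/2$. We can also use the two diagonals $y=y_\la+e^{\pm i\pi/4}s$ through the point $y_\la$ where $p_0=\la$. On them, for large $T$,
$$
\Big(R\,\frac{dy}{ds}\Big)^2=-s^2(1+o(1))\pm\frac iT(1+o(1)).
$$
This never belongs to $[0,\infty)$, so $\Im(R\,dy)$ keeps its sign when $R$ is continued analytically. The diagonals cross the cut. After a crossing from left to right the continued functions are $(-R,\varphi+\pi)$, so the return to the branches \eqref{Rphi} multiplies $W$ by $-i\sigma_1$. For a crossing from right to left the factor is $i\sigma_1$.

\subsection{The Riemann--Hilbert problem}

Integrating along the real axis, put
$$
g_\pm(\la)=\int_{\mp Y}^{y^0}R\,dx+G(\la).
$$
The function $g_\pm$ is holomorphic in $D_\pm$ and $D_\uparrow$. From
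$$
\omega=\la\,dx+\la^2dt+\tfrac12\big[v\,dx+(u-\tfrac12v^2)\,dt\big]+\OO(1/\la)
$$
we obtain
\beq\label{ginf}
g_+=\la(x+2TY)+\la^2(t+T)+\tfrac12\big(\tilde S-S_0(-2TY)\big)+\OO(1/\la).
\eeq
This defines a real function $\tilde S(x,t)$ with $\tilde S_x=\tilde v$. In the same way
\beq\label{ImG}
\Im G=2(t+T)\Re\la\,\Im\la+\OO(1)\quad\mbox{on}\quad\gamma_\pm ,
\eeq
where the bound depends only on the model and $T$. Since $\Im R\ge1/4$ on the real axis, we can fix $Y$ so large that
\beq\label{Img}
\pm\Im g_\pm\ge c\,\langle\la\rangle\quad\mbox{on}\quad\gamma_\pm .
\eeq

Define the matrix $N(\la)$ in $D_+$, $D_-$, $D_\uparrow$ by
$$
N_+=(f_1,f_2)\,e^{ig_+\sigma_3/\e},\qquad N_-=(f_3,f_4)\,e^{ig_-\sigma_3/\e},\qquad N_\uparrow=(\phi,\chi)\,e^{ig_+\sigma_3/\e}.
$$
The first two satisfy $N(\la)=\sigma_2\overline{N(\bar\la)}\sigma_2$, and we use this relation to define $N$ in $D_\downarrow$.

\begin{lemma}\label{l-jump}
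For a sufficiently large $\Lambda$ we have, up to errors $\OO(\e\langle\la\rangle^{-2})$,
$$
N_-^{-1}N_+=\begin{pmatrix}e^{2ih/\e}&-i\\-i&0\end{pmatrix}\ \mbox{ on }\gamma_0,
$$
$$
N_+^{-1}N_\uparrow=\begin{pmatrix}1&ie^{-2ih/\e}\\0&1\end{pmatrix}\ \mbox{ on }\gamma_+,\qquad
N_-^{-1}N_\uparrow=\begin{pmatrix}1&0\\-ie^{2ih/\e}&1\end{pmatrix}\ \mbox{ on }\gamma_- .
$$
For $|\Re\la|>\Lambda$ the exponentials are to be replaced by zero.
\end{lemma}

\pf We write $\simeq$ for equality up to a factor $1+\OO(\e)$. For $|\Re\la|\le\Lambda$ put $I_\pm=\int_{\mp Y}^{y_\al}R\,dx$. By \eqref{G}, $g_\pm=I_\pm+h$ on $\gamma_\pm$ and $g_\pm=I_\pm\pm h$ on $\gamma_0$.

{\it The arc $\gamma_0$.} We have $[f_3,f_4]\simeq1$ and
$$
(f_3,f_4)^{-1}(f_1,f_2)=\frac1{[f_3,f_4]}\begin{pmatrix}[f_1,f_4]&[f_2,f_4]\\ {[f_3,f_1]}&[f_3,f_2]\end{pmatrix}.
$$
Continue $f_1$ along the bottom line and $f_2$ along the top line. Lemma \ref{l-wkb} gives
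$$
[f_1,f_4]\simeq e^{-i(I_+-I_-)/\e},\qquad[f_3,f_2]\simeq e^{i(I_+-I_-+2\Pi)/\e}.
$$
Next continue each of them along its own line to a diagonal, through the cut, and along the opposite line to $\Re y=Y$. This gives
$$
[f_3,f_1]\simeq-i\,e^{-i(I_++I_-)/\e},\qquad[f_2,f_4]\simeq-i\,e^{i(I_++I_-)/\e}.
$$
The first formula follows. Its $(2,2)$ entry is $\simeq e^{2i(\Pi-h)/\e}$, which is exponentially small by \eqref{Pi} and $\Im h<2$.

{\it The arc $\gamma_+$.} Here
$$
N_+^{-1}N_\uparrow=\frac1{[f_1,f_2]}\begin{pmatrix}[\phi,f_2]&[\chi,f_2]\,e^{-2ig_+/\e}\\ {[f_1,\phi]}\,e^{2ig_+/\e}&[f_1,\chi]\end{pmatrix}.
$$
Evaluation at $y=-Y$ shows that the diagonal entries are $1+\OO(\e^2\langle\la\rangle^{-2})$ and that $[f_1,\phi]$ is bounded. So the $(2,1)$ entry is negligible by \eqref{Img}. For $\Re\la\le\Lambda$ continue $f_2$ along the top line and down the diagonal, through the cut, to the real axis. We get $[\chi,f_2]\simeq i\,e^{2iI_+/\e}$, as required.

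Now let $\la=l+ib$ with $l>\Lambda$ and $1/2<b<1$. Put $\hat y=l\,(1-\frac1{4T})$. Continue $f_2$ along the top line to $iH$, then vertically down, and then along the curve
$$
y=s+ik(s),\qquad k(s)=\frac{2(\hat y-s)}{l-P(s)},\qquad0\le s\le\hat y .
$$
Since $P(s)\le s$ and $|P'|\le1$, we have $l-P(s)\ge l/4T$, $0\le k\le2$ and $|k'|\le16T/l\le1$. By \eqref{glob}, $R=\la-P(s)-ikP'(s)+\OO(1/T)$ on the curve. Therefore
$$
\Im\Big(R\,\frac{dy}{ds}\Big)=b+\big(k\,(l-P)\big)'+\OO(1/T)=b-2+\OO(1/T)\le-\tfrac12 .
$$
Thus $f_2$ is of the second kind along the whole path, whose length is $\OO(l)$, with $m=\OO(1/l)$. There are no turning points between this path and the real axis. Evaluating $[\chi,f_2]$ at $\hat y$, we bound the $(1,2)$ entry by
$$
{\rm const}\cdot\exp\frac2\e\Big(\Im G-\Im\int_{y^0}^{\hat y}R\,dx\Big).
$$
On the real path $R=\la-p_0+\OO(1/l)$, so the imaginary part of the integral is $2Tb\hat y+\OO(1)$. By \eqref{ImG} the bracket equals $bl\,(2t+\frac12)+\OO(1)\le-bl+\OO(1)$. The constants here depend only on the model and $T$. This determines $\Lambda$.

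{\it The arc $\gamma_-$.} Since $g_+-g_-=\int_{-Y}^YR\,dx$, the columns of $N_\uparrow e^{-ig_-\sigma_3/\e}$ are $\phi$, $\chi$ normalized at $y=Y$, up to factors $1+\OO(\e\langle\la\rangle^{-2})$. We repeat the previous argument with the paths reflected by $y\mapsto-\bar y$ and with $f_3$ in place of $f_2$. The cut is now crossed from right to left, so in this normalization $[f_3,\phi]\simeq-i\,e^{-2iI_-/\e}$. \epf

\begin{lemma}\label{l-inf}
For fixed $\e$ we have $N\to e^{i\tilde S\sigma_3/2\e}$ as $\la\to\infty$, and $\psi(x,t)=2i\lim\la N_{12}/N_{22}$, where the limit is taken in $D_\uparrow$.
\end{lemma}

\pf The coefficients of the $t$-equation are bounded, so $\phi$ decays at $x=-\infty$ at all times. This determines it up to a factor. The ratio $\mu=\phi_2/\phi_1$ satisfies $\e\mu_x=2i\la\mu-\bar\psi-\psi\mu^2$. For $\Im\la\ge1/2$ the inverse of $\e\pal_x-2i\la$ has norm at most $1$ on bounded functions. For large $\la$, a contraction around $\bar\psi/(2i\la)+\e\bar\psi_x/(2i\la)^2$ gives a bounded solution $\mu=\bar\psi/(2i\la)+\OO(\la^{-2})$. It corresponds to a solution decaying at $-\infty$, hence to $\phi$. The Zakharov--Shabat system now yields
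$$
\e\,d\log\phi_1=-i(\la\,dx+\la^2dt)+\OO(1/\la).
$$
Similarly $\chi_1/\chi_2=\psi/(2i\la)+\OO(\la^{-2})$ and $\e\,d\log\chi_2=i(\la\,dx+\la^2dt)+\OO(1/\la)$. Together with \eqref{ginf} and the normalization at $y=-Y$, this proves the lemma in $D_\uparrow$. The region $D_\downarrow$ follows by symmetry. By Lemma \ref{l-jump}, $N_\pm$ has the same limit along the sides of the half-strip $D_\pm$. Inside it $|N_\pm|\le e^{C\langle\la\rangle^2}$, so the Phragm\'en--Lindel\"of principle completes the proof. \epf

\subsection{Parametrices and the end of the proof}

The rest is the usual steepest descent argument \cite{dkmvz}. Put
$$
\mathcal P^\infty=e^{-i\varphi_1\sigma_1/2},\qquad\varphi_1=\frac1{2i}\log\frac{\la-\bar\al_1}{\la-\al_1}=\frac{q_1}\la+\OO(\la^{-2}),
$$
with the cut along $\gamma_0\cup\bar\gamma_0$. There $\mathcal P^\infty_+=\mathcal P^\infty_-(-i\sigma_1)$.

In a small fixed disc around $\al_1$ define the conformal coordinate $\zeta$ by $\frac23\zeta^{3/2}=-ih/\e$, $0<\arg\zeta<2\pi$. The arcs $\gamma_0,\gamma_+,\gamma_-$ become the rays $\arg\zeta=0,\frac{2\pi}3,\frac{4\pi}3$. With $\varpi=e^{2\pi i/3}$ put
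$$
a_0=\Ai(\zeta),\qquad a_1=-i\varpi^2\Ai(\varpi^2\zeta),\qquad a_2=-\varpi\Ai(\varpi\zeta)=a_0+ia_1 .
$$
Let $\mathcal A$ be the Wronski matrix of the pair $(a_1,a_0)$ in $D_+$, of $(a_1,a_2)$ in $D_\uparrow$, and of $(ia_0,a_2)$ in $D_-$. Then $\mathcal A\,e^{ih\sigma_3/\e}$ has exactly the three jumps displayed in Lemma \ref{l-jump}. The asymptotics of the Airy function give
$$
\mathcal A\,e^{ih\sigma_3/\e}=\mathcal A^\infty\big(1+\OO(\zeta^{-3/2})\big),\qquad\mathcal A^\infty=\frac{\zeta^{-\sigma_3/4}}{2\sqrt\pi}\begin{pmatrix}-1&1\\-1&-1\end{pmatrix}.
$$
The matrices $\mathcal A^\infty$ and $\mathcal P^\infty$ have the same jump, so $\mathcal P^\infty(\mathcal A^\infty)^{-1}$ is holomorphic in the disc. Put $\mathcal P=\mathcal P^\infty(\mathcal A^\infty)^{-1}\mathcal A\,e^{ih\sigma_3/\e}$ in this disc, define $\mathcal P$ by symmetry in the conjugate disc, and put $\mathcal P=\mathcal P^\infty$ elsewhere. In the first disc
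$$
|\mathcal P^{\pm1}|\le{\rm const}\,\big(|\la-\al_1|+\e^{2/3}\big)^{-1/4}.
$$

The matrix $\mathcal E=e^{-i\tilde S\sigma_3/2\e}N\mathcal P^{-1}$ is bounded and tends to $1$ at infinity, by Lemma \ref{l-inf}. Denote its jump by $1+J$. By Lemmas \ref{l-phase} and \ref{l-jump}, $J=\OO(\e\langle\la\rangle^{-2})$ on the two circles and outside them. Inside the first disc $J=\OO\big(\e\,(|\la-\al_1|+\e^{2/3})^{-1/2}\big)$, and symmetrically in the second. Hence
$$
\|J\|_{L^1}=\OO(\e),\qquad\|J\|_{L^2}+\|J\|_{L^\infty}=\OO(\e^{2/3}).
$$
By Liouville's theorem
$$
\mathcal E(\la)=1+\frac1{2\pi i}\int\frac{\mathcal E_{\rm r}(s)J(s)}{s-\la}\,ds,
$$
where $\mathcal E_{\rm r}$ is the boundary value from the right of the oriented contour. The Cauchy operator is bounded in $L^2$, so $\|\mathcal E_{\rm r}-1\|_{L^2}=\OO(\e^{2/3})$. Therefore $\lim\la(\mathcal E-1)=\OO(\e)$ as $\la\to i\infty$. Since $\mathcal P^\infty=1-iq_1\sigma_1/(2\la)+\OO(\la^{-2})$, Lemma \ref{l-inf} gives
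$$
\psi(x,t)=\big(q_1+\OO(\e)\big)\,e^{i\tilde S/\e}.
$$
This is \eqref{asy}, and Theorem \ref{main} is proved. \epf

\begin{remark}\rm
The neighbourhood in Theorem \ref{main} is extremely small, as the scale $r=e^{-3\pi/\kappa}$ already indicates, and we have not described the solution in the zone that separates it from the initial line. The theorem does not exclude \eqref{conj} on other open sets of data, and it says nothing about critical points of Type I. It shows that a correct form of the Type II conjecture needs a hypothesis that is not generic, such as the global sign conditions on the phase that hold in the class of \cite{bt}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bt} M.~Bertola, A.~Tovbis, Universality for the focusing nonlinear Schr\"odinger equation at the gradient catastrophe point: rational breathers and poles of the tritronqu\'ee solution to Painlev\'e I, {\it Comm. Pure Appl. Math.} {\bf 66} (2013) 678--752.

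\bibitem{bm} D.~Bilman, P.~D.~Miller, A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation, {\it Comm. Pure Appl. Math.} {\bf 72} (2019) 1722--1805.

\bibitem{cm} S.~R.~Clarke, P.~D.~Miller, On the semi-classical limit for the focusing nonlinear Schr\"odinger equation: sensitivity to analytic properties of the initial data, {\it Proc. R. Soc. Lond. A} {\bf 458} (2002) 135--156.

\bibitem{cht} O.~Costin, M.~Huang, S.~Tanveer, Proof of the Dubrovin conjecture and analysis of the tritronqu\'ee solutions of $P_I$, {\it Duke Math. J.} {\bf 163} (2014) 665--704.

\bibitem{dkmvz} P.~Deift, T.~Kriecherbauer, K.~T.-R.~McLaughlin, S.~Venakides, X.~Zhou, Strong asymptotics of orthogonal polynomials with respect to exponential weights, {\it Comm. Pure Appl. Math.} {\bf 52} (1999) 1491--1552.

\bibitem{dvz} P.~Deift, S.~Venakides, X.~Zhou, New results in small dispersion KdV by an extension of the steepest descent method for Riemann--Hilbert problems, {\it Internat. Math. Res. Notices} (1997), no.~6, 285--299.

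\bibitem{du} B.~Dubrovin, On universality of critical behaviour in Hamiltonian PDEs, {\it Amer. Math. Soc. Transl. Ser. 2} {\bf 224} (2008) 59--109; arXiv:0804.3790.

\bibitem{dgk} B.~Dubrovin, T.~Grava, C.~Klein, On universality of critical behavior in the focusing nonlinear Schr\"odinger equation, elliptic umbilic catastrophe and the tritronqu\'ee solution to the Painlev\'e-I equation, {\it J. Nonlinear Sci.} {\bf 19} (2009) 57--94.

\bibitem{dgkm} B.~Dubrovin, T.~Grava, C.~Klein, A.~Moro, On critical behaviour in systems of Hamiltonian partial differential equations, {\it J. Nonlinear Sci.} {\bf 25} (2015) 631--707.

\bibitem{fhk} S.~Fujii\'e, N.~Hatzizisis, S.~Kamvissis, Semiclassical WKB problem for the non-self-adjoint Dirac operator with an analytic rapidly oscillating potential, arXiv:2204.07089.

\bibitem{fk} S.~Fujii\'e, S.~Kamvissis, Semiclassical WKB problem for the non-self-adjoint Dirac operator with analytic potential, arXiv:1904.05697.

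\bibitem{ga} P.~R.~Garabedian, {\it Partial Differential Equations}, Wiley, New York, 1964.

\bibitem{ge} P.~G\'erard, Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire, {\it S\'eminaire \'Equations aux D\'eriv\'ees Partielles} 1992--1993, Exp. XIII, \'Ecole Polytechnique, Palaiseau.

\bibitem{kmm} S.~Kamvissis, K.~T.-R.~McLaughlin, P.~D.~Miller, {\it Semiclassical Soliton Ensembles for the Focusing Nonlinear Schr\"odinger Equation}, Ann. of Math. Studies {\bf 154}, Princeton University Press, 2003.

\bibitem{po} Ch.~Pommerenke, {\it Boundary Behaviour of Conformal Maps}, Springer, Berlin, 1992.

\bibitem{tv} A.~Tovbis, S.~Venakides, Semiclassical limit of the scattering transform for the focusing nonlinear Schr\"odinger equation, arXiv:0903.2648.

\bibitem{tvz} A.~Tovbis, S.~Venakides, X.~Zhou, On semiclassical (zero dispersion limit) solutions of the focusing nonlinear Schr\"odinger equation, {\it Comm. Pure Appl. Math.} {\bf 57} (2004) 877--985.

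\bibitem{zs} V.~E.~Zakharov, A.~B.~Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, {\it Soviet Phys. JETP} {\bf 34} (1972) 62--69.

\end{thebibliography}

\end{document}
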